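# Orbifolds of the conifold, and large $N$ duality for Chern–Simons theory on spherical 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M=\mathbb S_3/G$ be a closed 3-manifold with finite fundamental group, and let $X_G$ be the orbifold quotient of the resolved conifold by $G$. We prove, in every genus, that the large $N$ expansion of the $\mathrm U(N)$ Chern–Simons matrix model of $M$ is an explicit Gaussian transform of the Gromov–Witten partition function of $X_G$. The identity covers all flat connections, and it exchanges Wilson loops along fibers with descendant insertions. At the trivial connection it expresses the $\mathfrak{gl}_N$ LMO invariant of $M$ through curve counts. This establishes, in the orbifold phase, the duality proposed by Borot and Brini for $G\subset\mathrm{SU}(2)$, which includes the Poincaré sphere, and extends it to all spherical space forms. We also show that the topological recursion computes the Gromov–Witten invariants of $X_G$, which is not toric when $G$ is non-abelian.

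**AMS Classification:** 14N35, 57K31, 60B20, 81T45.

## 1 Introduction

Throughout, $G\subset \mathrm U(2)$ is a finite group acting freely on the unit sphere $\mathbb S_3$ of $V=\mathbb C^2$. Up to orientation, the quotients $M=\mathbb S_3/G$ are all the closed 3-manifolds with finite fundamental group, by Perelman's theorem and [Sc, §4].

### 1.1 Scope

Gopakumar and Vafa [GV] discovered that Chern–Simons theory on $\mathbb S_3$ at large $N$ counts curves in the resolved conifold. Borot and Eynard [BE] analyzed the Chern–Simons matrix model of Seifert spaces, and found an algebraic spectral curve whenever $\pi_1(M)$ is finite. They asked for a dual Calabi–Yau threefold whose Gromov–Witten invariants are computed by the topological recursion on that curve. We prove such a duality for every $G$.

**The matrix model.** Let $\chi_0=1,\chi_1,\dots,\chi_r$ be the irreducible characters of $G$. For a conjugacy class $c$, let $\bar c$ be the inverse class and $n_c$ the order of a centralizer. Put $\Psi_{ic}=\overline{\chi_i(c)}/n_c$ and $\nu_i=\chi_i(1)/|G|$, so that
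$$\sum_i\Psi_{ic}\Psi_{i\bar c'}=\frac{\delta_{cc'}}{n_c},\qquad \sum_c n_c\Psi_{ic}\Psi_{j\bar c}=\delta_{ij}.\tag{1.1}$$
Write the eigenvalues of $c$ as $e^{2{\rm i}\pi\alpha},e^{2{\rm i}\pi\beta}$, with $\alpha,\beta\in\,]0,1[$ if $c\ne1$ and $(\alpha,\beta)=(0,1)$ if $c=1$. Set
$$\theta=\alpha-\beta,\qquad p=\tfrac12(\alpha+\beta-1).$$
The dependence of these numbers on $c$ is left implicit. Define $K_c$ by $K_c(0)=0$ and
$$2K_c'(x)+\frac2x=e^{-px}\,\frac{\cosh(\theta x/2)}{\sinh(x/2)}=\sum_{n\in\mathbb Z}\frac{\operatorname{tr}_V(c^n)}{x+2{\rm i}\pi n},\tag{1.2}$$
with symmetric summation. Let $K_{ij}=\sum_c n_c\Psi_{ic}\Psi_{j\bar c}K_c$. A flat connection is a representation $\rho$ of $G$, with character $\sum N_i\chi_i$ and dimension $N$. Its matrix model is
$$Z^{\rm CS}=\int\prod_i\Big[\frac1{N_i!}\prod_{l<l'}(x_{il}-x_{il'})^2\prod_{l=1}^{N_i}e^{-\nu_ix_{il}^2/2\hbar}\,\frac{dx_{il}}{2\pi}\Big]\exp\sum_{i,j,l,l'}K_{ij}(x_{il}-x_{jl'}).\tag{1.3}$$
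Expanding around the Gaussian model, with $t_i=\hbar N_i$, gives $\ln Z^{\rm CS}=\sum_g\hbar^{2g-2}F_g^{\rm CS}$. Here $F_g^{\rm CS}$ is the sum of a power series in $t_0,\dots,t_r$ and of the Gaussian term
$$\sum_i\frac{t_i^2}2\Big(\ln\frac{t_i}{\nu_i}-\frac32\Big),\qquad-\frac1{12}\sum_i\ln t_i,\qquad \frac{B_{2g}}{2g(2g-2)}\sum_it_i^{2-2g}\tag{1.4}$$
for $g=0$, $g=1$ and $g\ge2$ respectively. For $g=0$ the power series starts in degree 3. We use the variables $t=\hbar N$ and $s_c=\hbar\operatorname{tr}\rho(c)$, so that
$$t_i=\nu_it+\sum_{c\ne1}\Psi_{ic}s_c,\qquad Q:=e^{-t}.\tag{1.5}$$

**The threefold.** Let $Y$ be the total space of $V\otimes\mathcal O(-1)$ over $\mathbb P^1=\mathbb P(\mathbb C\oplus\det V^{-1})$. It is a $\mathrm{GL}(V)$-equivariant small resolution of the conifold $\{\langle\xi,v\rangle=0\}\subset V^*\oplus V$, whose smoothing is $T^*\mathbb S_3$. We set $X_G=[Y/G]$.

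The center of $\mathrm{GL}(V)$ fixes two points $P_\pm$, with tangent spaces $V\oplus\det V^{-1}$ and its dual. We work equivariantly for this action and set the equivariant parameter to 1. The weights at $P_\pm$ are then $\pm(1,1,-2)$. The class $h=-\frac12c_1(T\mathbb P^1)$ restricts to $\pm1$ at $P_\pm$.

Over each $c\ne1$ there is exactly one twisted sector of age 1. It is supported on $P_+$ if $p<0$, on $P_-$ if $p>0$, and on $\mathbb P^1$ if $p=0$. Let $\phi_c$ be its fundamental class, and put $\phi_1=h$. The Gromov–Witten potentials are
$$F_g^{\rm GW}(t,\tau)=\sum_{n,d}\frac1{n!}\Big\langle\Big(th+\sum_{c\ne1}\tau_c\phi_c\Big)^{\otimes n}\Big\rangle^{X_G}_{g,n,d},\tag{1.6}$$
with the unstable terms of degree 0 omitted. Degrees are rational, and the term of degree $d>0$ is proportional to $Q^d$.

### 1.2 Outline and main results: partition function

For $c\ne1$, let $(\alpha_*,\beta_*)$ be the angles of whichever of $c,\bar c$ has $p\le0$. With $\psi_0=\Gamma'/\Gamma$, put
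$$\lambda_c=\frac{\Gamma(\alpha_*)\Gamma(\beta_*)}{\Gamma(\alpha_*+\beta_*)},\qquad \kappa_c=2\psi_0(1)-\psi_0(\alpha_*)-\psi_0(\beta_*),$$
$$\tilde\kappa_c=\kappa_c\ \text{ if }p=0,\qquad \tilde\kappa_c=\lambda_c\,\frac{\Gamma(1-\alpha_*-\beta_*)}{\Gamma(1-\alpha_*)\Gamma(1-\beta_*)}\ \text{ if }p\ne0 .$$
These constants define a quadratic form, independent of $t$:
$$S(\tau,s)=\sum_{c\ne1}\frac1{n_c}\Big(\tfrac12\tilde\kappa_c\tau_c\tau_{\bar c}-\lambda_ce^{2{\rm i}\pi p}\tau_cs_{\bar c}+\tfrac12\kappa_cs_cs_{\bar c}\Big).\tag{1.7}$$

**Theorem 1.1.** *Every Taylor coefficient in $\tau$ of $F_g^{\rm GW}$ converges for large $t$ and extends analytically to $t>0$. For $t>0$, the point $\tau=0$ is a non-degenerate critical point of $S(\tau,0)-F_0^{\rm GW}(t,\tau)$. Up to an additive constant in genus 1,*
$$\boxed{Z^{\rm CS}(t,s)=e^{\frac{\zeta(3)-\zeta(2)t}{|G|\hbar^2}}\int\prod_{c\neq1}d\tau_c\,\exp\Big(\frac{S(\tau,s)}{\hbar^2}+\sum_{g\ge0}({\rm i}\hbar)^{2g-2}F_g^{\rm GW}(t,\tau)\Big).}\tag{1.8}$$

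The integral stands for the formal saddle point expansion at that critical point. The logarithms of the two sides are compared as series in $\hbar$ and $s$. Each coefficient on the right is analytic for $t>0$, and the coefficient on the left is its convergent expansion at $t=0$. For $G=1$ there is no integral, and (1.8) is the formula of [GV].

Section 2 relates (1.3) to topological invariants, and gives the following consequence.

**Corollary 1.2.** *Subtract the terms (1.4) from the logarithm of the right side of (1.8). In each genus, what remains is a power series in $(t,s)$. Its value at $s_c=t=N\hbar$ is the $\mathfrak{gl}_N$ LMO free energy of $M$, suitably oriented, up to the explicit prefactor of* [BL, Ma].

Section 3 sets up the graph sums in which both sides are expanded. In Section 4 we solve the matrix model around $s=0$, that is, around multiples of the regular representation. There the conjugacy classes decouple, and each leads to a hypergeometric equation. Section 5 finds the same equations in the quantum cohomology of $X_G$. Section 6 proves Theorem 1.1, together with:

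**Theorem 1.3.** *The Gromov–Witten invariants of $X_G$ in the stable range are computed by the topological recursion on the spectral curve of (1.3) at $s=0$. Near its ramification points this curve consists of $r+1$ copies of $\cosh y=e^{-t/2}\cosh(x/2)$, with $\omega_{0,1}=-\nu_i\,y\,dx$. The bidifferential is that of the matrix model plus the holomorphic term (6.2).*

### 1.3 Outline and main results: knot theory

Let $k>0$ be such that $e^{-2{\rm i}\pi k}$ is an eigenvalue of $c$, and order the angles so that $k+\alpha\in\mathbb Z$. The Hopf flow on $M$ then has a closed orbit of length $2\pi k$ in the class $\bar c$, which covers a fiber. Up to the factor $n_c$, its Wilson loop is represented in (1.3) by
$$\mathcal O_{c,k}=\sum_{i,l}\Psi_{ic}\,e^{kx_{il}}.$$
For trivial $\rho$, these observables generate the colored HOMFLY invariants of fiber knots studied in [BE].

Let $\mathbf 1_{c,\pm}$ be the localized class that restricts to the unit of the sector $c$ at $P_\pm$ and to 0 at $P_\mp$. Define
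$$\omega_{c,k}=e^{-2{\rm i}\pi p}\,\frac{\Gamma(2k+2p)}{\Gamma(k+\alpha)\Gamma(k+\beta)}\ \mathbf 1_{c,+}\times\begin{cases}2k+2p&\text{if }p\le0,\\-k&\text{if }p>0.\end{cases}\tag{1.9}$$

**Theorem 1.4.** *Insert $\exp(\hbar^{-1}\sum u_{c,k}\mathcal O_{c,k})$ in (1.3), and add $\sum u_{c,k}\,\omega_{c,k}/(1-k\psi)$ to the insertion in (1.6). Then (1.8) remains true as a series in the $u_{c,k}$.*

Descendant insertions of this form are the ones that define open Gromov–Witten invariants by localization [BC]. Theorem 1.4 is thus the Ooguri–Vafa half [OV] of the duality. The conventions and the proof are in Section 7.

### 1.4 Earlier work

The duality for $L(P,1)$ was proposed in [AKMV], and the spectral curves were matched in [HOY]. In that case the threefold is toric, so [BEO] and the remodeling theorem [EO2, FLZ] give access to all genera. The principle that a change of polarization acts by a Gaussian transform is explained in [ABK].

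For $G\subset\mathrm{SU}(2)$, the geometry $X_G$ and its resolution were proposed by Borot and Brini [BB]. They identified the curves of [BE] with degenerate Toda curves, and the case $E_8$ was completed in [Br]. The link with Gromov–Witten theory was left open. Non-toric remodeling has recently been obtained for $[\mathbb C^2/G]\times\mathbb C$ and its resolution in type $D$ [FLM, FL].

For general lens spaces, [BGST] report a mismatch of spectral curves and conclude that the duality fails in a fixed vacuum. Theorem 1.1 applies to the same matrix integrals and reaches a positive conclusion. It uses the orbifold that they mention as a possible way out, and it does not use their large $N$ solution.

Comparing two graph sums, and fixing an $R$-matrix by Stirling's formula, is the method of [EO2, DOSS, FLZ]. The two-point function of Section 4 is a form of the twist field Green function of [DFMS].

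Our results have three limits. We treat the orbifold $X_G$ and not its crepant resolutions. We say nothing about Seifert spaces with infinite fundamental group. For non-trivial $\rho$ and non-cyclic $G$, we take (1.3) as the definition of the Chern–Simons side (§2.3).

## 2 The matrix model and Chern–Simons theory

By (1.2), two eigenvalues of species $i,j$ at distance $x$ interact through the regularized product
$$\prod_{n\in\mathbb Z}(x+2{\rm i}\pi n)^{m_{ij}(n)},\qquad m_{ij}(n)=\frac1{|G|}\sum_{\gamma\in G}\overline{\chi_i(\gamma)}\chi_j(\gamma)\operatorname{tr}\gamma^n .$$
In this section we disregard prefactors that do not depend on the eigenvalues.

### 2.1 The trivial connection

Let $e$ be the number of scalars in $G$. Let $a_1,\dots,a_R$ be the orders of the exceptional fibers of $M\to\mathbb P(V)/G$. Over the $m$-th orbifold point lie $|G|/(ea_m)$ lines of $V$. The stabilizer of such a line is cyclic of order $ea_m$ and acts faithfully on it. Every non-scalar element has two eigenlines. Summing the eigenvalues line by line, and using $2-\sum_m(1-1/a_m)=2e/|G|$, we get
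$$m_{00}(n)=(2-R)\,\mathbb 1_{e\mid n}+\sum_m\mathbb 1_{ea_m\mid n}.$$
In the variable $\xi=x/e$ the interaction is therefore $\sinh^{2-R}(\xi/2)\prod_m\sinh(\xi/2a_m)$. The weight is $\exp(-\sigma\xi^2/2\hbar)$, where $\sigma=e^2/|G|$ is the absolute value of the Euler number. This is the model of [BE], and it computes the LMO invariant [BL, Ma]. The trivial connection has $s_c=t$ for all $c$, so Corollary 1.2 follows from Theorem 1.1.

### 2.2 Lens spaces

For $L(P,q)$ we have $m_{ij}(n)=\mathbb 1_{n\equiv i-j}+\mathbb 1_{qn\equiv i-j}$, with congruences modulo $P$. Put $\xi=x/P$, $i=qI$ and $j=qJ$. The interaction becomes
$$\sinh\Big(\frac\xi2+\frac{{\rm i}\pi(I-J)}P\Big)\sinh\Big(\frac\xi2+\frac{{\rm i}\pi q(I-J)}P\Big).$$
This is the integral that [BGST] derive, for every flat connection, from the Reshetikhin–Turaev invariant.

### 2.3 Other flat connections

In the localization of the path integral [BW, Kä], the exponent of $x+2{\rm i}\pi n$ is the $G$-invariant part of the index of $\mathcal O(n)\otimes\operatorname{Hom}(\rho_i,\rho_j)$ on $\mathbb P(V)$. On an element $\gamma$ with eigenvalues $\mu_1,\mu_2$, the index of $\mathcal O(n)$ has character $(\mu_1^{n+1}-\mu_2^{n+1})/(\mu_1-\mu_2)$. Adding the same expression for $(\gamma^{-1},-n)$ gives $\operatorname{tr}\gamma^n$, hence (1.3). This is a physical derivation, and no proof below depends on it.

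## 3 Graph sums

### 3.1 Definition

Let $Z^{\rm WK}(q)$ be the Witten–Kontsevich partition function, in the dilaton-shifted variables $q(z)=\sum_{m\ge0}q_mz^m$. Its genus $g$ free energy is homogeneous of degree $2-2g$, apart from the term $-\frac1{24}\ln(-q_1)$ in genus 1. It can therefore be expanded at any point with $q_0=0$ and $q_1\ne0$.

Take finitely many such points $q^\circ=(q^{\circ a})$ and a symmetric family $E^{aa'}(z,z')=\sum E^{aa'}_{mm'}z^mz'^{m'}$. Set
$$\mathcal A[q^\circ,E](\xi)=\exp\Big(\frac{\hbar^2}2\sum E^{aa'}_{mm'}\frac{\partial^2}{\partial q^a_m\partial q^{a'}_{m'}}\Big)\prod_aZ^{\rm WK}(q^a)\Big|_{q=q^\circ+\xi},\tag{3.1}$$
omitting the constant term in genus 1.

A term of genus $g$ and Taylor degree $n$ is called *stable* if $2g-2+n>0$. All terms of $\ln\mathcal A$ are stable, and each is a finite sum over stable graphs with edges $E$ and legs $\xi$. From the definition, for a symmetric matrix $C$,
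$$e^{\frac{\hbar^2}2\sum C_{mn}\partial_{\tau_m}\partial_{\tau_n}}\mathcal A[q^\circ,E]\Big(\xi+\sum\tau_m\xi_m\Big)=\mathcal A\Big[q^\circ,E+\sum C_{mn}\xi_m\otimes\xi_n\Big]\Big(\xi+\sum\tau_m\xi_m\Big).\tag{3.2}$$

### 3.2 Laplace transform

At a branch point $x_a$, write $x=x_a+\zeta^2/2$. The formal Laplace transform $\mathcal L_af=(2\pi z)^{-1/2}\int e^{-(x-x_a)/z}f\,dx$ is defined on Laurent series in $\zeta$ by
$$\zeta^{2m-1}\mapsto(2m-1)!!\,z^m,\qquad\zeta^{2m}\mapsto0\qquad(m\in\mathbb Z).$$
With $\partial_tf$ taken at fixed $x$, we have
$$\mathcal L_a\partial_xf=z^{-1}\mathcal L_af,\qquad -z\,\mathcal L_a\partial_tf=(-z\partial_t+\partial_tx_a)\mathcal L_af.\tag{3.3}$$

Consider a two-point function $W(x,x')$. Suppose that its part odd in $\zeta$ and in $\zeta'$ equals that of $\delta_{aa'}/(\zeta\zeta'(\zeta-\zeta')^2)$, up to a remainder which is $(\zeta\zeta')^{-1}$ times a holomorphic function. The *edge* of $W$ is $\mathcal L_a\otimes\mathcal L_{a'}$ applied to this remainder. The operator $\partial_x+\partial_{x'}$ sends the singular term to $-\delta_{aa'}(\zeta\zeta')^{-3}$, so the edge equals
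$$E^{aa'}=\frac{\delta_{aa'}+zz'\,(\mathcal L_a\otimes\mathcal L_{a'})(\partial_x+\partial_{x'})W}{z+z'}.\tag{3.4}$$

### 3.3 The one-matrix model

Let $Z^\circ(t,\mathcal V)$ be the formal one-cut Hermitian matrix model, with weight $e^{-\operatorname{Tr}\mathcal V/\hbar}$, 't Hooft parameter $t$, and the normalization of (1.3).

**Theorem 3.1** ([CE, EO1], with [Ey, DOSS]). *Let $W$ be the planar resolvent, $E^\circ$ the edge of the planar two-point function $W^\circ(x,x')$, and $w$ the first order variation of $W$ under $(t,\mathcal V)\to(t+\varepsilon,\mathcal V-U)$. The stable part of the Taylor expansion of $\ln Z^\circ(t+\varepsilon,\mathcal V-U)$ in $(\varepsilon,U)$ is $\ln\mathcal A[\mathcal LW,E^\circ](\mathcal Lw)$.*

Here $a$ runs over the two ends of the cut. The first two references express the free energies and their derivatives through the topological recursion. The last two write the topological recursion of any local curve as the graph sum (3.1).

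## 4 Spectral curve and 2-point function

### 4.1 The linear problem

Define $b>0$ by $\cosh(b/2)=Q^{-1/2}$, so that $b'=(1-Q)^{-1/2}$. Let $y(x)$ be the branch of
$$\boxed{\cosh y=\sqrt Q\,\cosh(x/2)}\tag{4.1}$$
that is holomorphic off $[-b,b]+2{\rm i}\pi\mathbb Z$ and positive for $x>b$. It has the following properties:

- $y$ changes sign across $[-b,b]$, and $y(x+2{\rm i}\pi)=y(x)+{\rm i}\pi$.
- $y=(x\mp t)/2+o(1)$ as $\operatorname{Re}x\to\pm\infty$.
- $y=y_\pm\zeta+O(\zeta^3)$ at $x=\pm b$, with $y_\pm^2=\pm\frac12\sqrt{1-Q}$.

We attach to each conjugacy class the function
$$v_c(x)=e^{-px}\,\frac{\cosh\theta y}{2\sinh y}.\tag{4.2}$$
Note that $v_1=-\partial_ty$.

The symbol $\oint$ denotes integration around $[-b,b]$ against $dx/2{\rm i}\pi$. For $x$ outside the contour, put $\hat f(x)=\oint f(x')/(x-x')$. Then $f-\hat f$ is holomorphic near the cut, so $\mathcal L_\pm\hat f=\mathcal L_\pm f$.

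Let $\mathcal W_m$ be the space of functions that are holomorphic off $[-b,b]$, vanish at infinity, and extend to the double cover of a neighborhood of the cut with poles only at $\pm b$, of order at most $m$ in $\zeta$. The *mass* of $w$ is $\oint w$. By (1.1), the saddle point equations of (1.3) decouple into one equation per class, with operator
$$(\mathcal T_cw)(x)=w(x+{\rm i}0)+w(x-{\rm i}0)+2\oint K_c'(x-x')\,w(x').$$

**Lemma 4.1.** *Let $t>0$ be small.*

1. *Given $\varepsilon$, and $U$ holomorphic near the cut, there is a unique $w\in\mathcal W_1$ of mass $\varepsilon$ with $\mathcal T_cw=-U'$. It is the sum of its Neumann series in $K_c$.*
2. *$W=-\hat y$ has mass $t$, and $\mathcal T_1W=x$.*
3. *$\mathcal T_c\hat v_c=0$.*

**Proof.** (1) Without $K_c$, this is the classical inversion formula on a segment. After rescaling $x$ by $\sqrt t$, the cut tends to $[-2,2]$. The term containing $K_c$ then has norm $O(\sqrt t)$ on bounded holomorphic functions outside a fixed contour.

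(3) The functions $\Phi^\pm=e^{-px\pm\theta y}/(2\sinh y)$ differ from $v_c$ by functions holomorphic near the cut. Put $f_+=1-\beta$ and $f_-=1-\alpha$. Under $x\to x+2{\rm i}\pi$, the function $\Phi^\pm$ is multiplied by $e^{2{\rm i}\pi f_\pm}$. Hence
$$\Phi^\pm(x)-\oint\frac{e^{f_\pm(x-x')}}{e^{x-x'}-1}\,\hat v_c(x')$$
is entire. It is bounded, and it tends to 0 in at least one of the directions $\operatorname{Re}x\to\pm\infty$. So it vanishes. The half-sum of the two kernels is $1/x+K_c'$, which gives $v_c=\hat v_c+\oint K_c'\,\hat v_c$. Since $v_c$ changes sign across the cut, (3) follows.

(2) In the same way, $x/2-y-\oint\frac12\coth\frac{x-x'}2\,W(x')$ is constant. Its two limits are $\pm\frac12(t-\oint W)$, so the mass is $t$ and the constant is 0. Adding the two boundary values gives the claim. $\square$

### 4.2 Hypergeometric periods

Let $\mathcal D_c=\partial_t(1-Q)\partial_t-\frac14(1-\theta^2)Q$.

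**Lemma 4.2.** *We have*
$$\mathcal D_cv_c=(\partial_x+p)^2v_c,\qquad(1-Q)\,\partial_t^2y=\partial_x^2y.\tag{4.3}$$

**Proof.** For a function $f$ of $C=\sqrt Q\cosh(x/2)$,
$$\big((1-Q)\partial_t^2-\partial_x^2\big)f=-\tfrac Q4\big((C^2-1)f''+Cf'\big),\qquad Q\,\partial_tf=-\tfrac Q2Cf'.$$
The first expression vanishes for $f=y$. For $f=\cosh\theta y/\sinh y$, use the Chebyshev equation $(C^2-1)f''+3Cf'=(\theta^2-1)f$. $\square$

Two solutions of $\mathcal D_c\Pi=p^2\Pi$ are
$$\Pi_c=Q^{-|p|}\,{}_2F_1(\alpha_*,\beta_*;1;1-Q),\qquad\tilde\Pi_c=Q^{-|p|}\,{}_2F_1(\alpha_*,\beta_*;\alpha_*+\beta_*;Q).\tag{4.4}$$
They are positive for $t>0$ and invariant under $c\to\bar c$. For $c=1$ we set $\Pi_1=\tilde\Pi_1=1$. By (4.3), the mass $\oint v_c$ solves the same equation. It is holomorphic at $t=0$ with value 1, so $\oint v_c=\Pi_c$.

For $c\ne1$, put $T_c=\Pi_c/\tilde\Pi_c$. Gauss's formula for ${}_2F_1$ near 1, and the constancy of the Wronskian, give
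$$\lambda_c/T_c=\kappa_c-\ln t+o(1)\quad(t\to0),\qquad(1-Q)\,\tilde\Pi_c^2\,\partial_tT_c=1/\lambda_c.\tag{4.5}$$

### 4.3 The two-point function

Let $W_c(x,x')$ be the solution of Lemma 4.1(1) with $\varepsilon=0$ and $U=1/(x'-x)$. Its Neumann series shows two things. First, $W_c(x,x')=W_{\bar c}(x',x)$. Second, near the branch points $W_c-W^\circ$ is $(\zeta\zeta')^{-1}$ times a holomorphic function.

For a function $\Pi(t)$, put $w_c=v_c/\Pi$, $w_{\bar c}=v_{\bar c}/\Pi$ and
$$\mathcal C_c[\Pi](x,x')=(1-Q)\Pi^2\big(\partial_xw_c(x)\,\partial_tw_{\bar c}(x')+\partial_tw_c(x)\,\partial_{x'}w_{\bar c}(x')\big).\tag{4.6}$$

**Lemma 4.3.** *$(\partial_x+\partial_{x'})W_c$ equals $\mathcal C_c[\Pi_c]$, with each $v$ replaced by $\hat v$.*

**Proof.** The operator $\mathcal T_c$ commutes with $\partial_x$ and $\partial_t$, and $\hat w_c$ has constant mass 1. As functions of $x$, both sides therefore lie in $\mathcal W_3$, have mass 0, and are killed by $\mathcal T_c$. Such a function has a holomorphic even part. By Lemma 4.1(1), it is determined by its coefficients of $\zeta^{-3}$ at $\pm b$. The same holds in $x'$, so it is enough to compare the coefficients of $(\zeta\zeta')^{-3}$.

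On the left, this coefficient is $-1$ at equal branch points and 0 at opposite ones. On the right, $w_c\sim g_{c,\pm}/\zeta$ with $g_{c,\pm}=e^{\mp pb}/(2y_\pm\Pi_c)$. Thus $\partial_xw_c\sim-g_{c,\pm}\zeta^{-3}$ and $\partial_tw_c\sim\pm b'g_{c,\pm}\zeta^{-3}$. At opposite branch points the two terms of (4.6) cancel. At equal ones they give $\mp2b'(1-Q)/(4y_\pm^2)=-1$. $\square$

### 4.4 All genera

The branch points are now $a=(i,\pm)$. For $a=(i,\epsilon)$ and $a'=(j,\epsilon')$, define
$$q^{\circ a}=-\nu_i\mathcal L_\epsilon y,\qquad E[\Pi]^{aa'}=\frac{\delta_{aa'}+zz'\sum_cn_c\Psi_{ic}\Psi_{j\bar c}\,(\mathcal L_\epsilon\otimes\mathcal L_{\epsilon'})\,\mathcal C_c[\Pi_c]}{z+z'}.\tag{4.7}$$
Define $E[\tilde\Pi]$ in the same way from the $\tilde\Pi_c$.

In (1.3), take $t_i=\nu_it+\varepsilon_i$ with $\varepsilon_i=\sum_c\Psi_{ic}s_c$, so that $s_1$ is a shift of $t$. Insert also a source $\exp(\hbar^{-1}\sum U_i(x_{il}))$, with $U_i=\sum_c\Psi_{ic}U_c$. Let $w^U_c(x)=\oint W_c(x,x')U_c(x')$.

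**Proposition 4.4.** *The stable part of the expansion of $\ln Z^{\rm CS}$ in $(s,U)$ is $\ln\mathcal A[q^\circ,E[\Pi]](\xi)$, where*
$$\xi^{(i,\pm)}=\sum_c\Psi_{ic}\,\mathcal L_\pm\big(s_cv_c/\Pi_c+w_c^U\big).$$
*The unstable terms that involve $U$ are $\hbar^{-2}\sum_cn_c^{-1}\oint U_{\bar c}\,\big(\delta_{c,1}W+s_cv_c/\Pi_c+\frac12w_c^U\big)$.*

**Proof.** Let $\mu$ be the measure with Stieltjes transform $W$. In the interaction, write $\hbar\sum_l\delta_{x_{il}}$ as $\nu_i\mu$ plus a fluctuation. Since $\sum_jK_{ij}\nu_j=\nu_iK_1$, the cross terms turn the potential of species $i$ into $\nu_i\mathcal V$, with $\mathcal V=x^2/2-2K_1*\mu$. By Lemma 4.1(2), the model $Z^\circ(\nu_it,\nu_i\mathcal V)$ has planar resolvent $\nu_iW$. Up to a factor $e^{f(t)/\hbar^2}$, we obtain
$$e^{-\sum_i\nu_i\mu(U_i)/\hbar^2}Z^{\rm CS}=e^{\hbar^2\sum_{i,j}K_{ij}(\delta/\delta U_i,\,\delta/\delta U_j)}\prod_ie^{-\nu_i\mu(U_i)/\hbar^2}Z^\circ(\nu_it+\varepsilon_i,\nu_i\mathcal V-U_i).$$

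Expand the logarithm of the right side in connected graphs. The edges are $2K_{ij}$, and the vertices are the Taylor coefficients of the logarithm of the product. After rescaling $x$ by $\sqrt t$, each edge costs a factor $\sqrt t$. For fixed genus and Taylor degree, the expansion is therefore finite at each order in $t$.

Because $\nu_i\mu(U_i)$ has been subtracted, no edge ends at a univalent vertex of genus 0. The unstable vertices met by edges are thus bivalent of genus 0, and they form chains. There are three kinds.

- A closed chain contributes only to the constant term in genus 1.
- Chains starting at an external $\varepsilon$ or $U$ sum to the Neumann series of Lemma 4.1(1). If they end at a second external variable, they give the quadratic terms in genus 0. If they end at a stable vertex, they give the leg $\xi$.
- Chains with both ends at stable vertices sum to the Neumann series of $W_{ij}-\delta_{ij}W^\circ$, where $W_{ij}=\sum_cn_c\Psi_{ic}\Psi_{j\bar c}W_c$.

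Now apply Theorem 3.1 at the stable vertices. By (3.2), the chains of the third kind replace $E^\circ$ by the edge of $W_{ij}$. By (3.4) and Lemma 4.3, this edge is $E[\Pi]$. $\square$

## 5 Gromov–Witten theory of $X_G$

The localized Chen–Ruan cohomology is $\bigoplus_c\mathcal H_c$, where $\mathcal H_c$ has basis $\mathbf 1_{c,\pm}$. The pairing $\eta$ couples $\mathcal H_c$ with $\mathcal H_{\bar c}$, and $\eta(\phi_c,\phi_{\bar c})=0$. Let $*$ be the quantum product at the point $th$.

### 5.1 Genus zero

**Lemma 5.1.** *The operator $h*$ preserves each $\mathcal H_c$, and*
$$h*h=\frac{\mathbf 1}{1-Q},\qquad\partial_t\big((1-Q)\tilde\Pi_c^2\,h*\phi_c\big)=-2p\,\tilde\Pi_c^2\,\phi_c,\qquad\eta(h*\phi_c,\phi_{\bar c})=\frac{-1}{n_c(1-Q)\tilde\Pi_c^2}.\tag{5.1}$$

**Proof.** A stable map to $X_G$ carries a $G$-cover of its source. In genus 0 with no twisted marking, this cover is trivial. The multiple cover formula for the conifold then gives
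$$F_0^{\rm GW}(t,0)=\big(\mathrm{Li}_3(Q)-t^3/6\big)/|G|,$$
which proves (5.1) for $c=1$.

With at most two twisted markings, the two monodromies are inverse to each other. This proves the first assertion. The cover then reduces to $\langle\gamma\rangle$, for a chosen $\gamma\in c$, in $n_c/|\langle\gamma\rangle|$ ways. The pairing changes by the same factor. So $h*$ on $\mathcal H_c$ can be computed on the toric orbifold $[Y/\langle\gamma\rangle]$.

For dual bases $(\varphi_m)$, $(\varphi^m)$, let
$$\mathcal Jv=v+\sum_m\Big\langle\!\!\Big\langle v,\frac{\varphi_m}{z-\psi}\Big\rangle\!\!\Big\rangle_0\,\varphi^m$$
be the fundamental solution at $th$. It satisfies $z\partial_t\mathcal Jv=\mathcal J(h*v)$. The mirror theorem [CCIT] states that the extended $I$-function of a semi-projective toric stack lies on Givental's cone. We extend by the sector of $\phi_c$ and differentiate in the extended variable at 0, where the mirror map is trivial. Up to a power of $Q$, the derivative is
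$$I_c=e^{th/z}\sum_{d}Q^d\,[1-h]_{d-p}\,[-1-h]_{d+p}\,[h]_{-d-\frac{1+\theta}2}\,[h]_{-d-\frac{1-\theta}2}\ \mathbf 1_{(d)},\tag{5.2}$$
$$[u]_D=\frac{\prod_{m\le0,\ m-D\in\mathbb Z}(u+mz)}{\prod_{m\le D,\ m-D\in\mathbb Z}(u+mz)}.$$
The sum has one branch $d\in\pm p+\mathbb N$ for each sign, with $\mathbf 1_{(d)}=\mathbf 1_{c,\pm}$. The ratio of consecutive terms gives
$$z^2\mathcal D_cI_c=(1-pz)^2I_c.\tag{5.3}$$

As $z\to\infty$, we have $I_c=\tilde\Pi_c\phi_c+O(1/z)$. Since $I_c$ is tangent to the cone at $th$, it follows that $I_c=\tilde\Pi_c\,\mathcal J\phi_c$. Apply $\mathcal J^{-1}$ to (5.3). The coefficient of $z$ is the second identity in (5.1).

Pairing that identity with $\phi_{\bar c}$ shows that $(1-Q)\tilde\Pi_c^2\,\eta(h*\phi_c,\phi_{\bar c})$ is constant. If $p=0$, the constant is $\int_{\mathbb P^1}h/n_c=-1/n_c$. If $p\ne0$, the term $d=|p|$ of (5.2) shows that the coefficient of $1/z$ in $\eta(\mathcal J\phi_c,\phi_{\bar c})$ starts with $Q^{2|p|}/(2|p|n_c)$. Differentiating in $t$ gives $-1/n_c$ again. $\square$

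### 5.2 The Givental–Teleman formula

The Gromov–Witten classes form a cohomological field theory over $\mathbb C[[Q^{1/|G|}]]$. At $Q=0$, its Frobenius algebra is the sum of two rescaled copies of the center of $\mathbb C[G]$ [JK]. It is therefore semisimple, with normalized idempotents $e_a$ indexed by $a=(i,\pm)$. By (5.1), $h*e_a=\pm b'e_a$.

Teleman's theorem [Te] says that such a theory is given by Givental's graph sum [Gi] for a unique symplectic series $R(z)=1+O(z)$. Moreover, the vectors $R(z)e_a\,e^{\pm b/z}$ solve the equation $z\partial_t=h*$. Put
$$\ell_a(v)=-{\rm i}\,\eta\big(e_a,R(z)^{-1}v\big).$$
By homogeneity of $Z^{\rm WK}$, the factor $-{\rm i}$ absorbs the substitution $\hbar\to{\rm i}\hbar$. With $\tau_1$ a shift of $t$, the stable part of $\sum_g({\rm i}\hbar)^{2g-2}F_g^{\rm GW}$ is thus
$$\ln\mathcal A\Big[-z\ell(\mathbf 1),\ \frac{\delta_{aa'}+(\ell_a\otimes\ell_{a'})(\eta^{-1})}{z+z'}\Big]\Big(\sum_c\tau_c\,\ell(\phi_c)\Big).\tag{5.4}$$
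The differential equation becomes, for constant $v$,
$$D_\pm\ell_a(v)=\ell_a(h*v),\qquad D_\pm=-z\partial_t\pm b'.\tag{5.5}$$

At $Q=0$, the series $R$ is given by the orbifold quantum Riemann–Roch theorem [Ts]. Let
$$\Upsilon_f(z)=\exp\sum_{m\ge1}\frac{(-1)^{m+1}B_{m+1}(f)}{m(m+1)}z^m$$
be the Stirling series of $\Gamma(1/z+f)$. It satisfies
$$\Upsilon_f(z)\Upsilon_{1-f}(-z)=1,\qquad\Upsilon_{f+1}(z)=(1+fz)\Upsilon_f(z).\tag{5.6}$$
Let $(\mathsf w_j)=\pm(1,1,-2)$ be the weights at $P_\pm$, and let $f_j\in[0,1[$ be the angles of $c$ there. For $c\neq1$, these are $(\alpha,\beta,\{-2p\})$ at $P_+$ and $(1-\alpha,1-\beta,\{2p\})$ at $P_-$, where braces denote the fractional part. Give negative numbers the argument $-\pi$. We can then choose the labels and signs of the $e_a$ so that, at $Q=0$,
$$\ell_{(i,\pm)}(\mathbf 1_{c,\pm})=y_\pm\Psi_{ic}\prod_{j=1}^3\mathsf w_j^{f_j}\,\Upsilon_{f_j}(z/\mathsf w_j),\qquad\ell_{(i,\pm)}(\mathbf 1_{c,\mp})=0.\tag{5.7}$$
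Indeed, $\mathbf 1_{c,\pm}$ is $\prod_j\mathsf w_j^{f_j}$ times the class sum of $c$. The eigenvalues of that class sum are the $\Psi_{ic}/\nu_i$, and $\eta(e_a,\mathbf 1)^2=\mp\nu_i^2/2=-\nu_i^2y_\pm^2$.

### 5.3 Identification with the spectral curve

**Proposition 5.2.** *For $a=(i,\pm)$ and every class $c$,*
$$\boxed{\ell_a(\phi_c)=e^{2{\rm i}\pi p}\,\Psi_{ic}\,\mathcal L_\pm v_c/\tilde\Pi_c.}\tag{5.8}$$
*Moreover, (5.4) equals $\ln\mathcal A[q^\circ,E[\tilde\Pi]]\big(\sum_c\tau_c\ell(\phi_c)\big)$.*

**Proof.** *The differential equation.* Both $F=\tilde\Pi_c\,\ell_a(\phi_c)$ and $F=\mathcal L_\pm v_c$ solve
$$\big(D_\pm(1-Q)D_\pm-\tfrac14(1-\theta^2)z^2Q\big)F=(1+pz)^2F.$$
For the first this follows from (5.1) and (5.5), and for the second from (3.3) and (4.3). Both are series in rational powers of $Q$ with coefficients in $\mathbb C[[z]]$. The lowest exponent $d$ of a non-zero solution obeys $(dz\pm1)^2=(1+pz)^2$, so $d=\pm p$. It is therefore enough to compare the coefficients of $Q^{\pm p}$.

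*The limit on the curve.* Put $x=\pm(b+\xi)$. Then $\cosh y=\cosh\frac\xi2+\sqrt{1-Q}\,\sinh\frac\xi2$, which tends to $e^{\xi/2}$ as $Q\to0$. Also $e^b=(4/Q)(1+O(Q))$. At $+b$, the Laplace integral tends to
$$\int_{\mathbb R}\frac{e^{\theta y}\,dy}{(\cosh y)^{2/z+2p+1}}=4^{1/z+p}\,\frac{\Gamma(1/z+\alpha)\Gamma(1/z+\beta)}{\Gamma(2/z+\alpha+\beta)}.$$
At $-b$, one replaces $(c,z)$ by $(\bar c,-z)$. Stirling's formula gives, to leading order in $Q$,
$$\mathcal L_+v_c\sim y_+\Big(\frac Q4\Big)^{p}\frac{\Upsilon_\alpha(z)\Upsilon_\beta(z)}{\Upsilon_{1+2p}(z/2)},\qquad\mathcal L_-v_c\sim-y_-\Big(\frac Q4\Big)^{-p}\frac{\Upsilon_{1-\alpha}(-z)\Upsilon_{1-\beta}(-z)}{\Upsilon_{1-2p}(-z/2)}.\tag{5.9}$$

*Comparison.* If $\pm p\le0$, the required coefficient is the value of $\ell_a(\phi_c)$ at $Q=0$. By (5.6), formula (5.7) agrees with $e^{2{\rm i}\pi p}\Psi_{ic}$ times the coefficient in (5.9).

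If $\pm p>0$, the class $\phi_c$ is supported at $P_\mp$, and we need the coefficient of $Q^{2|p|}$ in $\ell_a(\phi_c)$. By (5.1),
$$h*\phi_c=(\mp1+o(1))\,\phi_c-Q^{2|p|}(1+o(1))\,\mathbf 1_{c,\pm}.$$
So (5.5) shows that this coefficient is $\mp\ell_a(\mathbf 1_{c,\pm})|_{Q=0}\big/\big(2(1+pz)\big)$. By (5.6) and (5.7), this again agrees with (5.9). This proves (5.8).

*The base point.* We have $\mathbf 1=(1-Q)\,h*h$ and $v_1=-\partial_ty$. Equations (5.5), (3.3) and (4.3) give
$$-z\ell_a(\mathbf 1)=-z^2\nu_i\,\mathcal L_\pm\big((1-Q)\partial_t^2y\big)=-z^2\nu_i\,\mathcal L_\pm\partial_x^2y=q^{\circ a}.$$

*The edge.* Since $h*h$ is a multiple of $\mathbf 1$, we have $\eta(h*\phi_c,h*\phi_{\bar c})=0$. The pairing is thus antidiagonal in the bases $(\phi_c,h*\phi_c)$, and
$$\eta^{-1}=-\sum_cn_c(1-Q)\tilde\Pi_c^2\,\big(\phi_c\otimes(h*\phi_{\bar c})+(h*\phi_c)\otimes\phi_{\bar c}\big).$$
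Put $\tilde w_c=v_c/\tilde\Pi_c$. Up to the common factor $e^{2{\rm i}\pi p}\Psi_{ic}$, the map $\ell_a$ sends $\phi_c$ to $z\mathcal L_\pm\partial_x\tilde w_c$ and $h*\phi_c$ to $-z\mathcal L_\pm\partial_t\tilde w_c$. The phases of $c$ and $\bar c$ cancel, and we obtain $E[\tilde\Pi]$. $\square$

## 6 The duality

### 6.1 Proof of Theorem 1.3

The only part of (4.6) that depends on $\Pi$ is $-(1-Q)(\partial_t\ln\Pi)\,(\partial_x+\partial_{x'})\big(v_c(x)v_{\bar c}(x')\big)$. With (4.5) and (5.8), this gives
$$E[\Pi]=E[\tilde\Pi]-\sum_{c\ne1}\frac{n_c}{\lambda_cT_c}\,\ell(\phi_c)\otimes\ell(\phi_{\bar c}).\tag{6.1}$$
So $E[\tilde\Pi]$ is the edge of the bidifferential obtained from that of the matrix model, $\big(W_{ij}+\delta_{ij}(x-x')^{-2}\big)dx\,dx'$, by adding
$$\sum_{c\ne1}\frac{n_c\Psi_{ic}\Psi_{j\bar c}}{\lambda_c\Pi_c\tilde\Pi_c}\,v_c(x)\,v_{\bar c}(x')\,dx\,dx'.\tag{6.2}$$
By [Ey, DOSS], the graph sum of Proposition 5.2 is the topological recursion for these data. $\square$

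### 6.2 Proof of Theorem 1.1

By Proposition 5.2, each stable Taylor coefficient of $F_g^{\rm GW}$ is a polynomial in $1/y_\pm$ and in the coefficients of $q^\circ$, $E[\tilde\Pi]$ and $\ell(\phi_c)$. These are analytic for $t>0$ and have convergent expansions at $Q=0$.

Next we compute the unstable terms. There is no term linear in $\tau_c$, $c\neq1$, in genus 0. The quadratic part of $S(\tau,0)-F_0^{\rm GW}$ is $\frac12\sum_{c\ne1}H_c\tau_c\tau_{\bar c}/n_c$, where
$$H_c=\tilde\kappa_c-n_c\langle\!\langle\phi_c,\phi_{\bar c}\rangle\!\rangle_0 .$$
By (5.1) and (4.5), $\partial_tH_c=\lambda_c\partial_tT_c$. As $t\to\infty$, we have $H_c=\tilde\kappa_c+t\,\mathbb 1_{p=0}+o(1)$. Gauss's formulas give the same behavior for $\lambda_cT_c$. Hence
$$H_c=\lambda_cT_c>0.$$
This proves the first two assertions of the theorem.

We now evaluate the integral in (1.8), keeping $\tau_1=s_1$ as a spectator variable. This is legitimate because formal Gaussian integration commutes with differentiation in a parameter. The quadratic part of the exponent is stationary at
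$$\tau_c=e^{-2{\rm i}\pi p}\,s_c/T_c.\tag{6.3}$$
By definition of the saddle point expansion, the integral is, up to a constant,
$$\prod_{c\ne1}T_c^{-1/2}\cdot\exp\frac1{\hbar^2}\Big(-F_0^{\rm GW}\big|_{\le2}+\sum_{c\ne1}\frac{\kappa_c-\lambda_c/T_c}{2n_c}\,s_cs_{\bar c}\Big)\cdot\exp\Big(-\frac{\hbar^2}2\sum_{c\ne1}\frac{n_c\,\partial_{\tau_c}\partial_{\tau_{\bar c}}}{\lambda_cT_c}\Big)\mathcal A[q^\circ,E[\tilde\Pi]].\tag{6.4}$$
Here $F_0^{\rm GW}|_{\le2}$ is the Taylor polynomial of degree 2 of $F_0^{\rm GW}(t+s_1,0)$, and the last factor is evaluated at (6.3). By (3.2), (6.1) and (5.8), that factor equals
$$\mathcal A[q^\circ,E[\Pi]]\Big(\sum_c\Psi_{ic}\,s_c\,\mathcal L_\pm v_c/\Pi_c\Big).$$
This is the graph sum of Proposition 4.4.

The two sides of (1.8) therefore have the same stable Taylor coefficients in $(t,s)$ along $s=0$. They agree in genus $g\ge2$, and they differ by a constant in genus 1. In genus 0 they differ by a polynomial of degree at most 2 in $(t,s)$.

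It remains to see that this polynomial vanishes. Modulo $s^3$, the genus 0 part of the right side of (1.8) is
$$\frac{\zeta(3)-\zeta(2)t+t^3/6-\mathrm{Li}_3(e^{-t})}{|G|}+\sum_{c\ne1}\frac{\kappa_c-\lambda_c/T_c}{2n_c}\,s_cs_{\bar c}.$$
As $t\to0$, the first term is $t^2(\ln t-\frac32)/(2|G|)+O(t^3)$. By (4.5), $\kappa_c-\lambda_c/T_c=\ln t+o(1)$. By (1.1), these are exactly the corresponding terms of the Gaussian part (1.4). The rest of $F_0^{\rm CS}$ starts in degree 3, so the polynomial is zero. $\square$

**Example.** Let $G\subset\mathrm{SU}(2)$. The genus 0 vertex $-q_0^3/6q_1$ gives
$$\langle\!\langle\phi_{c_1},\phi_{c_2},\phi_{c_3}\rangle\!\rangle_0=-\frac{\#\{(\gamma_j)\in c_1\times c_2\times c_3:\ \gamma_1\gamma_2\gamma_3=1\}}{|G|\,(1-Q)\prod_j{}_2F_1(\alpha_j,1-\alpha_j;1;Q)}.$$
The third derivatives of $F_0^{\rm CS}$ at $s=0$ are obtained by changing the overall sign, and replacing the argument $Q$ of each ${}_2F_1$ by $1-Q$. For the Poincaré sphere, the angles of the non-trivial classes are $\frac12,\frac13,\frac14,\frac15,\frac25,\frac16,\frac1{10},\frac3{10}$.

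## 7 Wilson loops

### 7.1 Conventions and the disk

The insertion $\omega/(1-k\psi)$ means $z\omega/(z-\psi)$, evaluated at $z=1/k$ degree by degree. The proof below shows that there is no pole at that point. In degree 0 and genus 0, we use the usual values
$$\Big\langle\frac v{z-\psi}\Big\rangle=z\,\eta(v,\mathbf 1),\qquad\Big\langle\frac v{z-\psi},v'\Big\rangle=\eta(v,v'),\qquad\Big\langle\frac v{z-\psi},\frac{v'}{z'-\psi}\Big\rangle=\frac{\eta(v,v')}{z+z'}.$$
Put $P_{c,k}=\oint e^{kx}v_{\bar c}$.

**Lemma 7.1.** *At $z=1/k$, we have $\eta(\omega_{c,k},\mathcal J\phi_{\bar c})=-k\,e^{-2{\rm i}\pi p}\,P_{c,k}/(n_c\tilde\Pi_c)$.*

**Proof.** Let $n=k+\alpha-1$, a non-negative integer. In $P_{c,k}$ we may replace the integrand by $e^{(k+p)x+\theta y}/(2\sinh y)$. This function is $2{\rm i}\pi$-periodic and decays at $-\infty$. So $P_{c,k}$ is the constant term of its expansion at $+\infty$. We have
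$$\frac{e^{\theta y}}{2\sinh y}=\sum_{j\ge0}\binom{2j-\theta}j\big(\sqrt Q\,e^{x/2}(1+e^{-x})\big)^{\theta-1-2j}.$$
Hence $P_{c,k}$ is $Q^{-k-p}$ times a polynomial in $Q$ of degree at most $n$, with constant term
$$\binom{2n-\theta}n=\frac{\Gamma(2k+2p)}{\Gamma(k+\alpha)\Gamma(k+\beta)}.$$
By (4.3), $\mathcal D_cP_{c,k}=(k+p)^2P_{c,k}$, and this determines the other coefficients.

By (5.3), which also holds for $c=1$ by (5.1), the component of $\tilde\Pi_c\mathcal J\phi_{\bar c}$ along $\mathbf 1_{\bar c,+}$ is a multiple of
$$Q^{-1/z-p}\,{}_2F_1\big(1-\alpha-\tfrac1z,\ 1-\beta-\tfrac1z;\ 1-2p-\tfrac2z;\ Q\big).$$
By (5.2), the factor is 1 if $p\ge0$, and $(-2-2pz)^{-1}$ if $p<0$.

At $z=1/k$, the three parameters are $-n$, $\theta-n$ and $\theta-2n$. A denominator can vanish only if $\theta\in\{0,-1\}$. It then has a simple zero, while the numerator has a double zero. So every coefficient is regular, and the series stops at degree $n$. It is therefore proportional to $P_{c,k}$. Finally, $n_c\,\eta(\mathbf 1_{c,+},\mathbf 1_{\bar c,+})$ equals 1 if $p\ne0$ and $-\frac12$ if $p=0$. With (1.9), this gives the stated constant. $\square$

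### 7.2 Proof of Theorem 1.4

Let $\Pi$ stand for either $\Pi_c$ or $\tilde\Pi_c$. Put $m=P_{c,k}/\Pi$, $m'=P_{\bar c,k'}/\Pi$ and $w_c=v_c/\Pi$. Consider the four quantities
$$\begin{aligned}
\text{leg of }u_{c,k}:&\quad\Psi_{ic}\,(1-Q)\Pi^2\,\frac{\partial_tm\ \mathcal L_\pm w_c-kz\,m\ \mathcal L_\pm\partial_tw_c}{1-kz},\\
\text{disk}:&\quad\delta_{c,1}\,\frac{(1-Q)\,\partial_tm}{k^2|G|},\\
\text{mixed term}:&\quad m/n_c,\\
\text{annulus}:&\quad(1-Q)\Pi^2\,\frac{k\,m\,\partial_tm'+k'm'\,\partial_tm}{n_c(k+k')}.
\end{aligned}\tag{7.1}$$

**The matrix model.** Apply Proposition 4.4 with $U_c=\sum_ku_{c,k}e^{kx}$. Integrate Lemma 4.3 by parts against the exponentials, and use (4.3) for the disk. We find (7.1) with $\Pi=\Pi_c$. The mixed term is the coefficient of $u_{c,k}s_{\bar c}$ in genus 0.

**Gromov–Witten theory.** We use the standard comparison of descendants with ancestors [Gi]. Let $\omega^*$ be the image of $\omega_{c,k}$ under the adjoint of $\mathcal J|_{z=1/k}$. In stable terms, the insertion becomes the leg $\ell(\omega^*)/(1-kz)$. The three unstable correlators are
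$$\frac{\eta(\omega^*,\mathbf 1)}{k^2},\qquad\frac{\eta(\omega^*,\phi_{\bar c})}k,\qquad\frac{\eta(\omega^*,\omega'^*)}{k+k'}.$$
They enter (1.8) with a minus sign.

Let $j$ be the quantity computed in Lemma 7.1. Then $\eta(\omega^*,\phi_{\bar c})=j$ and $\eta(\omega^*,h*\phi_{\bar c})=k^{-1}\partial_tj$. By (5.1),
$$\omega^*=-n_c(1-Q)\tilde\Pi_c^2\,\big(k^{-1}\partial_tj\ \phi_c+j\ h*\phi_c\big).$$
Substituting (5.8), we find (7.1) with $\Pi=\tilde\Pi_c$. The mixed term is now the coefficient of $e^{-2{\rm i}\pi p}u_{c,k}\tau_{\bar c}$.

**The Gaussian integral.** Write $\tilde m,\tilde m',\tilde w_c$ for the quantities built with $\tilde\Pi_c$. By (4.5), passing from $\tilde\Pi_c$ to $\Pi_c$ in (7.1) has three effects:

- it adds $-\Psi_{ic}\,\tilde m\,\mathcal L_\pm\tilde w_c/(\lambda_cT_c)$ to the leg;
- it divides the mixed term by $T_c$;
- it adds $-\tilde m\tilde m'/(n_c\lambda_cT_c)$ to the annulus.

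For $c=1$ nothing changes. In the integral (1.8), the mixed term replaces $s_c$ by $s_c-\sum_ku_{c,k}\tilde m/\lambda_c$ in the part of the exponent linear in $\tau$. Making this replacement in the saddle point (6.3), and in the term $-\lambda_cs_cs_{\bar c}/(2n_cT_c)$ of (6.4), produces exactly these three effects. All terms that contain some $u_{c,k}$ therefore agree. The others agree by Theorem 1.1. $\square$
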